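\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{defns}[thm]{Definitions}
\newtheorem{notation}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\thmref}[1]{Theorem~\ref{#1}}
\newcommand{\propref}[1]{Proposition~\ref{#1}}
\newcommand{\lemref}[1]{Lemma~\ref{#1}}
\newcommand{\secref}[1]{\S\ref{#1}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ess}{\operatorname{Ess}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\ra}{\rightarrow}

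\begin{document}

\title{The growth of nilpotence in group cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast nilpotence in mod $p$ group cohomology can grow. Among groups of order $p^m$ the largest nilpotence degree is $p^{m/2-O(\sqrt m)}$, and among groups of $p$--rank $r$ it is $p^{\Theta(r^2)}$. This holds for both the algebraic and the topological nilpotence degree. The same construction disproves the Essential Conjecture of M\`ui and Marx at every odd prime, by means of an essential class whose $(p-1)$st power is nonzero. It also gives connected compact Lie groups, at every prime, whose nilpotence degrees grow faster than any polynomial in the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and $G$ a compact Lie group, and write $H^*(BG)$ for cohomology with coefficients in $\F_p$. Quillen \cite{quillen} proved that a class which restricts to zero on every elementary abelian $p$--subgroup of $G$ is nilpotent. This paper asks how high a power of such a class can be nonzero.

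There are three natural ways to measure this.

\begin{defns}
{\bf (a)} Let $h(G)$ be the largest $h$ such that $f^h\neq 0$ for some homogeneous class $f$ which restricts to zero on all elementary abelian $p$--subgroups.

\noindent{\bf (b)} Let $d^{alg}(G)$ be the largest $d$ such that the $d$th power of the nilradical of $H^*(BG)$ is nonzero.

\noindent{\bf (c)} Let $d^{\U}(G)$ be the largest $d$ such that the $d$--fold suspension of some nonzero unstable module over the Steenrod algebra embeds in $H^*(BG)$.
\end{defns}

\begin{notation}
The largest rank of an elementary abelian $p$--subgroup of $G$ is $r(G)$, and the largest central one is $C(G)$. The dual of an elementary abelian $p$--group $E$ is $E^{\#}=H^1(BE)$, and $\beta$ is the Bockstein.
\end{notation}

The third invariant is due to Henn, Lannes, and Schwartz \cite{hls}. They show that, with $d=d^{\U}(G)$, the algebra $H^*(BG)$ embeds in $\prod_E H^*(BE)\otimes H^{\leq d}(BC_G(E))$; see also \cite[\S 2.3]{kuhn}. A class vanishing on every $E$ lands in the ideal where the second tensor factor has positive degree, and the $(d+1)$st power of this ideal is zero. One thus has
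\begin{equation}\label{compare}
h(G)\leq d^{\U}(G) \qquad\text{and}\qquad h(G)\leq d^{alg}(G)\leq d^{\U}(G)+r(G),
\end{equation}
where the term $r(G)$ can be omitted if $p=2$.

\subsection{Growth with the order and with the rank}

Upper bounds for these invariants have been much studied. If $G$ has a faithful complex representation of dimension $n$, then $d^{\U}(G)\leq n^2$ \cite{hls}. For a $p$--group $P$, Kuhn \cite{kuhn} bounded $d^{\U}(P)$ in terms of the restriction map to $C(P)$, and deduced estimates from the subgroup structure of $P$. He conjectured a bound linear in $n$, which Totaro \cite[Ch.~13]{totaro} proved for $p$--groups.

These bounds can be as large as a power of $|P|$, and much less has been known in the other direction. Avrunin and Carlson \cite{ac} showed that nilpotent classes in the cohomology of $2$--groups can have arbitrarily large height; see also \cite{ik}. For odd $p$, Minh \cite{minh2} found a nilpotent class with nonzero $p$th power. We know of no earlier lower bound which grows like a power of the order. Our main theorem finds the exact exponent.

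\begin{thm}\label{order thm}
Let $d$ be any one of $h$, $d^{alg}$, $d^{\U}$. For all sufficiently large $m$,
$$p^{\,m/2-3\sqrt m}\ \leq\ \max_{|P|=p^m} d(P)\ \leq\ 3p^{\,m/2}.$$
\end{thm}

By transfer, the upper bound holds for every finite group with a Sylow subgroup of order $p^m$. One can instead fix $r(G)$, which is the Krull dimension of $H^*(BG)$. The growth is then faster than exponential.

\begin{thm}\label{rank thm}
Let $d$ be any one of $h$, $d^{alg}$, $d^{\U}$. For all $r\geq 24$,
$$p^{\,r^2/16-r}\ \leq\ \max_{r(G)\leq r} d(G)\ \leq\ p^{\,2r^2}.$$
Here $G$ may range over finite $p$--groups, or over all compact Lie groups.
\end{thm}

In both theorems the main content is the lower bound, which is attained by groups of nilpotence class two. The upper bounds are short deductions from work of Kuhn, Totaro, and Symonds \cite{symonds}. \thmref{order thm} says that the estimates coming from Chern classes have the right exponent.

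\subsection{Essential classes}

Let $\Ess(P)\subseteq H^*(BP)$ be the ideal of classes which restrict to zero on all proper subgroups of a $p$--group $P$. Suppose that $P$ is not elementary abelian. The Essential Conjecture of M\`ui \cite{mui} and Marx \cite{marx} asserts that $\Ess(P)^2=0$, and Minh \cite{minh1} proved that $f^p=0$ for each $f\in\Ess(P)$. Green \cite{green} disproved the conjecture at the prime $2$, using the Sylow subgroup of $SU_3(4)$. The essential ideal of that group has cube zero, and Green asked whether there are groups for which higher powers are nonzero. As far as we know, both this question and the conjecture at odd primes have remained open.

\begin{thm}\label{ess thm}
Let $p$ be odd.

\noindent{\bf (a)} A nonabelian group of order $p^{14}$ has an essential class $f$ with $f^{p-2}\neq 0$.

\noindent{\bf (b)} A nonabelian group of order $p^{126}$ has an essential class $f$ with $f^{p-1}\neq 0$.
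\end{thm}

So the Essential Conjecture fails at every prime, the exponent in Minh's theorem is best possible, and no fixed power of the essential ideal vanishes for all nonabelian groups of prime power order.

\subsection{Connected groups}

Adams conjectured that $h(G)=0$ when $G$ is connected and $p$ is odd. Fan \cite{fan} has recently shown that $PU(p^2)$ is a counterexample. The class he constructs has odd degree, and so has square zero. For nilpotent classes when $p=2$, see \cite{kameko}. We show that, for connected groups, nilpotence is not even polynomially bounded in the dimension.

\begin{thm}\label{lie thm}
Let $p$ be any prime, let $J\geq 5$, and let $N=(J+1)^2(2J+1)^2$. There is a quotient $G$ of $U(p)^N$ by a finite central subgroup with $h(G)\geq p^{J-5}$.
\end{thm}

\subsection{The construction}

All of our lower bounds come from one family of groups.

\begin{defn}
Let $1\leq J\leq n/2$, let $V=\F_{p^n}$, and let $D$ be the set of integers $j$ with $J\leq j\leq n/2$. Let $\Gamma(n,J)$ be the set $V\times V^D$ with the product
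$$(u,(z_j))\cdot(v,(z'_j))=(u+v,\ (z_j+z'_j+uv^{p^j})).$$
\end{defn}

This is a central extension of the additive group $V$, so classes in $H^*(BV)$ may be inflated to it.

\begin{thm}\label{bockstein thm}
If $\lambda_1,\dots,\lambda_N\in V^{\#}$ are nonzero, not necessarily distinct, and $N\leq (p-1)p^{J-1}$, then $\beta\lambda_1\cdots\beta\lambda_N\neq 0$ in $H^*(B\Gamma(n,J))$.
\end{thm}

The point is that much shorter products can already vanish on all elementary abelian subgroups.

\begin{ex}
Let $p=2$ and $\Gamma=\Gamma(2J,J)$, a group of order $2^{4J}$. As $(u,z)^2=(0,u^{1+2^J})$, every involution maps to zero in $V$. Thus each nonzero $\lambda\in V^{\#}$ is a nilpotent class of degree one in $H^*(B\Gamma)$, while the theorem says that $\lambda^{2^J}\neq 0$.
\end{ex}

We prove a more general form of \thmref{bockstein thm} in \secref{nonvanishing section}, by filtering the cochains of $\Gamma(n,J)$ so that the class in question has larger weight than anything which could kill it. Theorems \ref{order thm} and \ref{rank thm} are proved in \secref{growth section}, \thmref{ess thm} in \secref{ess section}, and \thmref{lie thm} in \secref{lie section}.

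\begin{rem}
The groups $\Gamma(n,J)$ are relatives of Higman's Suzuki $2$--groups \cite{higman}. The basis of $H^1$ that we use, permuted cyclically by Frobenius, is the one used for $SU_3(4)$ by Clark \cite{clark} and Green \cite{green}. Passing to an associated graded Hopf algebra is the method of May \cite{may}; what matters here is the choice of weights.
\end{rem}

\section{A nonvanishing theorem}\label{nonvanishing section}

Fix $n$ and $J$, and let $\Gamma=\Gamma(n,J)$. We write $k$ for $\F_{p^n}$ when it serves as a coefficient field. Steenrod operations are extended $k$--linearly to $H^*(-;k)$, and a class on $V$ is given the same name as its inflation to $\Gamma$.

\subsection{Some classes and relations}

For $a\in\Z/n$, define $x_a\in H^1(BV;k)=\Hom(V,k)$ by $x_a(u)=u^{p^a}$, and let $y_a=\beta x_a$. The $x_a$ form a basis of $H^1(BV;k)$, so the $y_a$ generate a polynomial algebra $S\subseteq H^*(BV;k)$. Each $\lambda\in V^{\#}$ has the form $u\mapsto\Tr(\alpha u)$ for a unique $\alpha\in k$, and then
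\begin{equation}\label{rational}
\lambda=\sum_a\alpha^{p^a}x_a,\qquad \beta\lambda=\sum_a\alpha^{p^a}y_a.
\end{equation}
If $\lambda\neq0$, {\em every} coefficient in these sums is nonzero.

We need cocycles representing the $y_a$. Let
$$\sigma(s,t)=(s^p+t^p-(s+t)^p)/p\in\Z[s,t].$$
Given a finite group $G$ and $x\in\Hom(G,k)$, let $\langle x\rangle\in H^2(BG;k)$ be the class of the cocycle $(g,g')\mapsto\sigma(x(g),x(g'))$. The map $x\mapsto\langle x\rangle$ is the connecting homomorphism for the sequence of Witt vectors $0\ra k\ra W_2(k)\ra k\ra 0$. So it is additive, and $\langle\lambda\rangle=\beta\lambda$ if $\lambda$ takes values in $\F_p$. Clearly $\langle\alpha x\rangle=\alpha^p\langle x\rangle$ for $\alpha\in k$.

The Milnor primitives $Q_0=\beta,Q_1,Q_2,\dots$ are derivations. At all primes they satisfy $Q_j\lambda=(\beta\lambda)^{p^j}$ and $Q_j\beta\lambda=0$ for $\lambda\in V^{\#}$. If $\{\alpha_i\}$ is a basis of $V$ with dual basis $\{\lambda_i\}$, then $x_a=\sum_i\alpha_i^{p^a}\lambda_i$, and therefore
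\begin{equation}\label{operations}
\langle x_{a-1}\rangle=y_a,\qquad Q_jx_a=y_{a-j}^{p^j},\qquad Q_jy_a=0.
\end{equation}

For $a\in\Z/n$ and $j\in D$, define functions $\Gamma\ra k$ by $X_a(u,z)=u^{p^a}$ and $Z_{j,a}(u,z)=z_j^{p^a}$. Each $X_a$ is a homomorphism, and
\begin{equation}\label{coproduct}
Z_{j,a}(gg')=Z_{j,a}(g)+Z_{j,a}(g')+X_a(g)X_{a+j}(g').
\end{equation}
Let $\|a\|$ denote the distance from $a$ to the nearest multiple of $n$. By \eqref{coproduct} and graded commutativity,
\begin{equation}\label{relations}
x_ax_b=0\ \text{ in } H^*(B\Gamma;k)\quad\text{whenever }\|a-b\|\geq J.
\end{equation}

Let $\phi\colon S\ra k$ be the algebra map with $\phi(y_0)=1$ and $\phi(y_a)=0$ for $a\neq0$.

\begin{thm}\label{key thm}
Let $f\in S$ be a homogeneous polynomial of degree $N\leq(p-1)p^{J-1}$ in the $y_a$. If $\phi(f)\neq0$, then $f\neq0$ in $H^{2N}(B\Gamma;k)$.
\end{thm}

By \eqref{rational}, $\phi(\beta\lambda)\neq0$ for all nonzero $\lambda\in V^{\#}$, so this implies \thmref{bockstein thm}.

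\subsection{The weight filtration}

Let $\OO$ be the Hopf algebra of all functions $\Gamma\ra k$. We call the $X_a$ and the $Z_{j,a}$ its {\em generators}. They satisfy $X_a^p=X_{a+1}$ and $Z_{j,a}^p=Z_{j,a+1}$. The functions $u^i$ with $0\leq i<p^n$ are a basis for the functions on $V$, so the monomials in the generators with all exponents less than $p$ are a basis for $\OO$.

Let $\epsilon>0$ be a real number, to be chosen later. Give the generators the weights
$$w(X_a)=p^a+\epsilon\quad(0\leq a\leq n-1),\qquad w(Z_{j,a})=w(X_a)+w(X_{a+j})+\epsilon.$$
The representatives of $a$ and $a+j$ in $\{0,\dots,n-1\}$ differ by $j$ or by $n-j$, and so by at least $J$. Thus every generator has weight at most
$$W=p^{n-1}+p^{n-1-J}+3\epsilon.$$
Extend $w$ additively to basis monomials, and to tensor products of these. The weight of a nonzero element of $\OO^{\otimes s}$ is the largest weight of a basis element occurring in it. This gives each $\OO^{\otimes s}$ a finite increasing filtration.

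\begin{lem}\label{gr lemma}
The product and coproduct of $\OO$ respect the filtration, and
$$\gr\OO=\bigotimes_T k[T]/(T^p),$$
where $T$ runs over the generators, and each $T$ is primitive.
\end{lem}

\begin{proof}
For each generator $T$, the generator $T^p$ has weight strictly less than $p\,w(T)$. So a product of basis monomials either is a basis monomial, of the expected weight, or reduces to one of smaller weight. This identifies $\gr\OO$ as an algebra. The $X_a$ are primitive, and the term $X_a\otimes X_{a+j}$ in \eqref{coproduct} has weight less than $w(Z_{j,a})$. As the coproduct is an algebra map, the lemma follows.
\end{proof}

The standard cochain complex $C^*$ of $\Gamma$ has $C^s=\OO^{\otimes s}$, with differential $\delta$ built from the coproduct. So it is a filtered complex, and $\gr C^*$ is the corresponding complex for $\gr\OO$. The cohomology of $\gr C^*$ is graded by weight.

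\begin{lem}\label{weight lemma}
Let $N\geq1$.

\noindent{\bf (a)} $H^{2N-1}(\gr C^*)$ is zero in weights greater than $(pN-p+1)W$.

\noindent{\bf (b)} For each generator $T$, the $N$th cup power of the cocycle $\sigma(T\otimes1,1\otimes T)$ is nonzero in $H^{2N}(\gr C^*)$.
\end{lem}

\begin{proof}
The algebra dual to the coalgebra $k[T]/(T^p)$ is $k[t]/(t^p)$. So the cohomology of one tensor factor is $\Ext^*_{k[t]/(t^p)}(k,k)$. From the periodic resolution, this is one dimensional in each degree, of weight $ip\,w(T)$ in degree $2i$ and $(ip+1)w(T)$ in degree $2i+1$, and a nonzero class of degree $2$ is not nilpotent. The nonzero cocycle $\sigma(T\otimes1,1\otimes T)$ represents such a class, as $k[T]/(T^p)$ is zero in weight $p\,w(T)$. The K\"unneth theorem now gives (b).

For (a), a class of degree $s$ in one factor has weight at most $(ps/2)W$ if $s$ is even, and at most $(ps/2-(p/2-1))W$ if $s$ is odd. A product of such classes of total degree $2N-1$ has a factor of odd degree. Its weight is thus at most $\bigl(p(2N-1)/2-(p/2-1)\bigr)W=(pN-p+1)W$.
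\end{proof}

\begin{proof}[Proof of \thmref{key thm}]
We may assume that $N\geq1$. Let $M=pN\,w(X_{n-1})$. The hypothesis on $N$ gives $pN-p+1<(p-1)p^J$, which can be rewritten as
$$(pN-p+1)(p^{n-1}+p^{n-1-J})<pN\cdot p^{n-1}.$$
So we can choose $\epsilon$ small enough that $(pN-p+1)W<M$.

By \eqref{operations}, $y_a$ is represented by $\sigma(X_{a-1}\otimes1,1\otimes X_{a-1})$, all of whose terms have weight $p\,w(X_{a-1})$. This weight is strictly largest when $a=0$. Taking cup products, we represent $f$ by a cocycle $\tilde f$ of weight $M$ whose image in $\gr_MC^{2N}$ is $\phi(f)$ times the $N$th cup power of $\sigma(X_{n-1}\otimes1,1\otimes X_{n-1})$.

Suppose that $\tilde f=\delta b$, and choose $b\in C^{2N-1}$ of least possible weight $M'$. If $M'>M$, the image of $b$ in $\gr_{M'}C^{2N-1}$ is a cocycle, and hence a coboundary by \lemref{weight lemma}(a). We could then lower the weight of $b$ by subtracting a coboundary. So $M'\leq M$. But then the image of $\tilde f$ in $\gr_MC^{2N}$ is a coboundary, contradicting \lemref{weight lemma}(b).
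\end{proof}

\section{Growth with the order and with the rank}\label{growth section}

\thmref{bockstein thm} remains true for any group through which the map $\Gamma\ra V$ factors. We will find such a group which is only a little larger than $V$, and whose abelian subgroups all have small image in $V$.

\subsection{Commutator forms}

A homomorphism $V^D\ra\F_p$ has the form $z\mapsto\sum_j\Tr(\alpha_jz_j)$ for a unique $\alpha\in V^D$. Pushing out $\Gamma$ along it gives a central extension of $V$ by $\F_p$ with commutator form
$$B_\alpha(u,v)=\sum_{j\in D}\Tr\bigl(\alpha_j(uv^{p^j}-vu^{p^j})\bigr).$$
Let $\B\subseteq\Lambda^2V^{\#}$ be the vector space consisting of these forms. The next lemma is a rank estimate of the kind familiar from \cite{dg}.

\begin{lem}\label{forms lemma}
If $U<V$ has rank at most $n-2J+1$, then the restriction map $\B\ra\Lambda^2U^{\#}$ is onto.
\end{lem}

\begin{proof}
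If not, some nonzero $\tau\in\Lambda^2U\subseteq\Lambda^2V$ is annihilated by $\B$. Consider the nonzero $n\times n$ matrix with entries $\tau_{a,b}=(x_a\wedge x_b)(\tau)\in k$. Its rank is at most the rank of $U$.

Since $B_\alpha(\tau)=\sum_j\Tr(\alpha_j\tau_{0,j})$, we have $\tau_{0,j}=0$ for all $j\in D$. Since $\tau_{a+1,b+1}=\tau_{a,b}^p$ and $\tau_{b,a}=-\tau_{a,b}$, whether $\tau_{a,b}$ vanishes depends only on $\|a-b\|$. Let $l$ be the largest value of $\|a-b\|$ for which it does not vanish, so that $l\leq J-1$.

Now consider the submatrix $(\tau_{a,b+l})$ with $0\leq a,b<n-2l$. Its diagonal entries are nonzero. If $b>a$, then $l<b+l-a<n-l$, and so $\tau_{a,b+l}=0$. The submatrix is thus invertible, of size $n-2l\geq n-2J+2$. This is a contradiction.
\end{proof}

\subsection{The lower bounds}

We now choose forms from $\B$ at random, adapting the counting argument that Ol'shanskii \cite{ol} used to construct $p$--groups with small abelian subgroups.

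\begin{prop}\label{lower prop}
Let $t$ and $n$ be positive integers with $3t+4\leq n\leq t^2/2$. There is a group $P$ of order $p^{n+t}$ and class two such that
$$r(P)\leq2t\qquad\text{and}\qquad h(P)\geq p^{\lfloor(n-3t)/2\rfloor-2}.$$
\end{prop}

\begin{proof}
Let $J=\lfloor(n-t)/2\rfloor$, so that $J\geq t+2$ and $t+1\leq n-2J+1$. Choose $\alpha(1),\dots,\alpha(t)\in V^D$ independently and uniformly at random. By \lemref{forms lemma}, the forms $B_{\alpha(i)}$ all vanish on a given subgroup of rank $t+1$ with probability
$$p^{-t\binom{t+1}{2}}\leq p^{-n(t+1)}.$$
There are fewer than $p^{n(t+1)}$ such subgroups. So we can fix a choice for which the $B_{\alpha(i)}$ do not all vanish on any of them.

Let $P$ be the central extension of $V$ by $\F_p^t$ obtained by pushing out $\Gamma(n,J)$ along the corresponding map $V^D\ra\F_p^t$. The $B_{\alpha(i)}$ vanish on the image in $V$ of any abelian subgroup of $P$, so this image has rank at most $t$. Hence $P$ is nonabelian and $r(P)\leq2t$.

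Let $L\subseteq V^{\#}$ be a subspace of dimension $t+1$, and let $f=\prod\beta\lambda\in H^*(BP)$, with one nonzero $\lambda$ taken from each line in $L$. On any abelian subgroup of $P$, one of these $\lambda$ restricts to zero, and thus so does $f$. On the other hand, $f$ has fewer than $p^{t+1}$ factors, so $f^{p^{J-t-2}}$ has fewer than $p^{J-1}$. By \thmref{bockstein thm}, this power pulls back to a nonzero class on $\Gamma(n,J)$. Finally, $J-t-2=\lfloor(n-3t)/2\rfloor-2$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{order thm} and \ref{rank thm}]
By \eqref{compare}, it is enough to treat $h$. Given a large $m$, take $t=\lceil\sqrt{2m}\,\rceil$ and $n=m-t$. The exponent in the proposition is at least $m/2-2\sqrt{2m}-9/2$, which eventually exceeds $m/2-3\sqrt m$.

Given $r\geq24$, take $t=\lfloor r/2\rfloor$ and $n=\lfloor t^2/2\rfloor$. The exponent is at least
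$$t^2/4-3t/2-11/4\ \geq\ r^2/16-7r/8-2\ \geq\ r^2/16-r.\qedhere$$
\end{proof}

\subsection{The upper bounds}

Let $P$ be a nontrivial finite $p$--group, and let $C=C(P)$ have rank $c$. Let $e(P)$ be the top degree of $H^*(BC)\otimes_{H^*(BP)}\F_p$. Kuhn \cite[\S1.2]{kuhn} proved that $d^{\U}(P)\leq e(P)$. So if $\nu_1,\dots,\nu_c$ is a basis of $C^{\#}$, and each $(\beta\nu_i)^{n_i}$ is the restriction of a class on $P$, then
\begin{equation}\label{kuhn bound}
d^{\U}(P)\leq e(P)\leq\sum_{i=1}^c(2n_i-1).
\end{equation}

\begin{proof}[Proof of the upper bound in \thmref{order thm}]
This is the Chern class argument of \cite{kuhn,totaro}. Choose an irreducible complex representation of $P$ on which $C$ acts by the character $\nu_i$. Its dimension $n_i$ is at most $[P:C]^{1/2}$, and its top Chern class restricts to $(\beta\nu_i)^{n_i}$. Thus
$$d^{\U}(P)\leq2c\,p^{-c/2}\cdot p^{m/2}.$$
If $p=2$, then $2c\,p^{-c/2}<3$. If $p$ is odd, then $2c\,p^{-c/2}\leq4/3$ and $r(P)\leq m\leq p^{m/2}$. Now apply \eqref{compare}.
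\end{proof}

For the bound in terms of the rank, let $\mathbf p=p$ if $p$ is odd, and $\mathbf p=4$ if $p=2$. We use three known results about finite $p$--groups.

\begin{itemize}
\item If $A$ is maximal among the normal abelian subgroups of $P$ of exponent dividing $\mathbf p$, then $A$ contains every element of $C_P(A)$ of order dividing $\mathbf p$. This is due to Alperin \cite{alperin}.
\item If all elements of $Q$ of order dividing $\mathbf p$ are central, then $Q$ can be generated by $r(Q)$ elements. This is due to Thompson \cite[III.12.2]{huppert} for odd $p$, and to Mann \cite{mann} for $p=2$.
\item If every subgroup of $Q$ can be generated by $r$ elements, then $Q$ has a subgroup $R$ of index at most $p^{r(\lceil\log_2r\rceil+3)}$ such that $\beta\nu$ extends to $R$ for each $\nu\in C(R)^{\#}$. This is due to Symonds \cite[Thm.~4.1 and Prop.~3.3]{symonds}.
\end{itemize}

\begin{proof}[Proof of the upper bound in \thmref{rank thm}]
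First let $P$ be a finite $p$--group with $r(P)\leq r$. Choose $A$ as in the first result, and let $Q=C_P(A)$. A Sylow $p$--subgroup of the automorphism group of $A/A^p$ has order at most $p^{\binom r2}$, and at most $|A^p|^r\leq p^{r^2}$ automorphisms of $A$ act trivially on $A/A^p$. So $[P:Q]\leq p^{\binom r2+r^2}$.

The second result applies to every subgroup of $Q$, and the third then provides a subgroup $R<Q$ with $[P:R]\leq p^b$, where
$$b=\tbinom r2+r^2+r(\lceil\log_2r\rceil+3).$$
If $C'$ is a complement to $C\cap R$ in $C$, then $RC=R\times C'$ and $C<C(R)\times C'$. So for each $\nu\in C^{\#}$, the class $\beta\nu$ extends to $RC$. Take the Evens norm of such an extension from $RC$ to $P$. As $C$ is central, the double coset formula \cite[Ch.~6]{evens} shows that this norm restricts to $(\beta\nu)^{[P:RC]}$ on $C$. By \eqref{kuhn bound} and \eqref{compare}, all three invariants of $P$ are at most $2rp^b$. This is at most $p^{2r^2}$ when $r\geq24$.

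Now let $G$ be compact Lie. Then $H^*(BG)$ embeds in $\prod_PH^*(BP)$, where $P$ runs over the finite $p$--subgroups of $G$: one restricts to a maximal $p$--toral subgroup, and approximates that by finite subgroups \cite{feshbach}. A nonzero product of nilpotent classes thus remains nonzero on some $P$. So does a nonzero $d$--fold suspension of an unstable module, and its image is again such a suspension. The bounds for $d^{alg}(G)$ and $d^{\U}(G)$ follow, and with them the bound for $h(G)$.
\end{proof}

\begin{rem}
Both proofs bound $e(P)$ from above, and $e(P)\geq h(P)$. So Theorems \ref{order thm} and \ref{rank thm} also hold for Kuhn's invariant $e$ of finite $p$--groups.
\end{rem}

\section{Products of essential classes}\label{ess section}

In this section $p$ and $n$ are odd, and $\Gamma=\Gamma(n,J)$.

\subsection{Two reductions}

As $n$ is odd, the forms $x_a\wedge x_{a+j}$ with $a\in\Z/n$ and $j\in D$ are linearly independent. Thus $B_\alpha=\sum_{j,a}\alpha_j^{p^a}x_a\wedge x_{a+j}$ is nonzero whenever $\alpha\neq0$, and so $[\Gamma,\Gamma]=V^D$. The maximal subgroups of $\Gamma$ are therefore the kernels of the nonzero $\lambda\in V^{\#}$. In particular, a class in $H^*(B\Gamma;k)$ lies in $\Ess(\Gamma)\otimes k$ if it is divisible by $\lambda$ or by $\beta\lambda$ for each such $\lambda$.

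Next, it is enough to find the classes of \thmref{ess thm} in even degree with coefficients in $k$. For let $f_1,\dots,f_l$ be a basis of $\Ess(\Gamma)$ in some even degree, and let $s<p$. If the polynomial $(\sum t_if_i)^s$ in the variables $t_i$ is nonzero at a point of $k^l$, then, having degree less than $p$, it is nonzero at a point of $\F_p^l$.

\subsection{The group $\Gamma(7,3)$}

\begin{proof}[Proof of \thmref{ess thm}(a)]
The group $\Gamma=\Gamma(7,3)$ has order $p^{14}$. By \eqref{relations}, $x_0$ annihilates $x_3$ and $x_4$, and $x_2$ annihilates $x_5$ and $x_6$. Also $x_0^2=x_2^2=0$. So with $\lambda$ as in \eqref{rational},
$$x_0\lambda x_2=\alpha^px_0x_1x_2,$$
and $x_0x_1x_2$ is essential. The essential ideal is closed under Steenrod operations, so, by \eqref{operations}, it contains
$$f=\det\bigl(y_{a-j}^{p^j}\bigr)_{0\leq a,j\leq2}=\pm Q_0Q_1Q_2(x_0x_1x_2).$$
The map $\phi$ sends this matrix to the identity, so $\phi(f)=1$. The polynomial $f^{p-2}$ has degree $(p-2)(p^2+p+1)<(p-1)p^2$, and so it is nonzero on $\Gamma$ by \thmref{key thm}.
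\end{proof}

This disproves the Essential Conjecture for $p\geq5$. To include $p=3$, and to reach Minh's bound, we need an essential polynomial of degree at most $p^{J-1}$ on which $\phi$ is nonzero.

\subsection{A lemma about annihilators}

\begin{lem}\label{ann lemma}
Let $G$ be a finite group, let $x\in H^1(BG;k)$, and let $u\in H^*(BG;k)$ have even degree. If $ux=0$, then $u^{p-1}\langle x\rangle=0$.
\end{lem}

\begin{proof}
Let $g\in G$ act on $k[T]$ by $T\mapsto T+x(g)$. Let $M_i$ be the submodule of polynomials of degree at most $i$, and let $\pi_i\colon M_i\ra k$ be the $G$--map given by the coefficient of $T^i$. The connecting map of $0\ra k\ra M_1\ra k\ra0$ is multiplication by $\pm x$, so $u$ lifts along $\pi_1$. Taking the $(p-1)$st power of a lift gives $v\in H^*(G;M_{p-1})$ with $\pi_{p-1}(v)=u^{p-1}$.

The class $\langle x\rangle$ maps to zero under the inclusion of the constants $k\subseteq M_{p-1}$. Indeed, the cochain $g\mapsto\sigma(T,x(g))\in M_{p-1}$ has coboundary
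$$\sigma(T+x(g),x(g'))-\sigma(T,x(g)+x(g'))+\sigma(T,x(g))=\sigma(x(g),x(g')).$$

For $F_1,F_2\in M_{p-1}$, let
$$\{F_1,F_2\}=\sum_{i=0}^{p-1}(-1)^iF_1^{(i)}F_2^{(p-1-i)},$$
where the superscripts denote derivatives. This polynomial has degree less than $p$, and its derivative telescopes to zero, so it is a constant. As differentiation commutes with translation, we have a $G$--invariant pairing $M_{p-1}\otimes M_{p-1}\ra k$. It satisfies $\{1,F\}=(p-1)!\,\pi_{p-1}(F)=-\pi_{p-1}(F)$. Pairing the image of $\langle x\rangle$ with $v$ now gives $0=-\langle x\rangle u^{p-1}$.
\end{proof}

\subsection{The group $\Gamma(21,6)$}

Now let $\Gamma=\Gamma(21,6)$, which has order $p^{126}$. We represent $\Z/21$ by the integers from $-14$ to $6$. Relation \eqref{relations} says that $x_ax_b=0$ if $6\leq|a-b|\leq15$. Define elements of $S$ by
$$\Delta_{a,b}=y_ay_{b-1}^p-y_by_{a-1}^p,\qquad\eta=\Delta_{0,1}\,y_0^p.$$
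Then $\eta$ is a polynomial of degree $2p+1$, and $\phi(\eta)=1$.

\begin{lem}\label{eta lemma}
The following hold in $H^*(B\Gamma;k)$.

\noindent{\bf (a)} $\eta\,y_b=0$ if $-14\leq b\leq-5$.

\noindent{\bf (b)} $\eta\,y_a^{p^j}x_b=0$ if $6\leq a+j-b\leq15$ and $-14\leq b-j\leq-5$.
\end{lem}

\begin{proof}
By \eqref{operations}, $\Delta_{a,b}=\pm Q_0Q_1(x_ax_b)$, so this class vanishes whenever $x_ax_b$ does. If $-14\leq b\leq-6$, we thus have $\Delta_{0,b}=\Delta_{1,b}=0$, and the identity
$$\Delta_{0,1}y_b-\Delta_{0,b}y_1+\Delta_{1,b}y_0=0$$
shows that $\Delta_{0,1}y_b=0$. Also $\Delta_{-5,1}=0$, that is, $y_{-5}y_0^p=y_1y_{-6}^p$. Multiplying by $\Delta_{0,1}$ gives $\eta\,y_{-5}=0$. This proves (a).

For (b), apply $Q_j$ to $x_bx_{a+j}=0$ to get $y_a^{p^j}x_b=y_{b-j}^{p^j}x_{a+j}$, and use (a).
\end{proof}

\begin{proof}[Proof of \thmref{ess thm}(b)]
Let $A=(p-1)p^4$ and $B=(p-1)p^3$, and let
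$$f=\eta^{p-1}y_0^{A+B}.$$
This polynomial has degree $(p-1)(2p+1)+p^5-p^3\leq p^5$, and $\phi(f)=1$. So $f^{p-1}\neq0$ on $\Gamma$, by \thmref{key thm} with $J=6$. It remains to show that $f$ is divisible by $\beta\lambda$ for each nonzero $\lambda\in V^{\#}$.

Let $R$ be the quotient of the ring $H^{even}(B\Gamma;k)$ by the annihilator of $\eta^{p-1}$. It suffices to show that $\beta\lambda$ divides $y_0^{A+B}$ in $R$. By \eqref{rational} and \lemref{eta lemma}(a), in $R$ we have
$$\beta\lambda=\alpha(y_0-\ell_--\ell_+),$$
where $\alpha\neq0$, $\ell_-$ is a linear combination of $y_{-4},\dots,y_{-1}$, and $\ell_+$ is a linear combination of $y_1,\dots,y_6$. By \eqref{operations}, $y_0=\langle x_{-1}\rangle$, and $\ell_-=\langle\xi\rangle$ for some linear combination $\xi$ of $x_{-5},\dots,x_{-2}$.

Applying \lemref{eta lemma}(b) term by term, we find that in $H^*(B\Gamma;k)$
$$\eta\,\ell_+^{p^4}x_{-1}=0,\qquad\eta\,y_0^{p^4}\xi=0,\qquad\eta\,\ell_+^{p^3}\xi=0.$$
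(In these three cases $a+j-b$ lies in $[6,11]$, $[6,9]$, and $[6,14]$ respectively, and $b-j$ always lies in $[-9,-5]$.) \lemref{ann lemma} converts these into the following relations in $R$:
$$y_0\,\ell_+^A=0,\qquad\ell_-\,y_0^A=0,\qquad\ell_-\,\ell_+^B=0.$$
Since $y_0-\ell_+\equiv\ell_-$ modulo $\beta\lambda$,
$$y_0^{A+B}\equiv y_0\,\ell_+^{A+B-1}+\ell_-\sum_{i=1}^{A+B-1}y_0^i\,\ell_+^{A+B-1-i}\pmod{\beta\lambda}.$$
The first term on the right is zero. So is each of the others, as either $i\geq A$ or $A+B-1-i\geq B$.
\end{proof}

\begin{rem}
We do not know whether the nilpotence degree of the ideal $\Ess(P)$ is bounded when the prime is held fixed.
\end{rem}

\section{Connected groups}\label{lie section}

In this section $p$ is any prime, $J\geq5$, $n=2J+1$, and $\Gamma=\Gamma(n,J)$. By \lemref{forms lemma}, the forms in $\B$ do not all vanish on any subgroup of $V$ of rank two or more. A connected group has no classes of degree one, so we will encode $V$ by means of $\Lambda^2V^{\#}$.

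Fix a basis $\lambda_1,\dots,\lambda_n$ of $V^{\#}$. Let $\Sigma$ consist of the $\lambda_i$ and the sums $\lambda_i+\lambda_j$ with $i<j$. Then $|\Sigma|=(J+1)(2J+1)$.

\subsection{Some linear algebra}

In this subsection, exterior products are written by juxtaposition. An element of $\Lambda^2$ is {\em decomposable} if it is a product of two vectors, possibly zero.

\begin{lem}\label{linear lemma}
Let $W$ be a finite dimensional $\F_p$--vector space. Suppose that a linear map $\theta\colon\Lambda^2V^{\#}\ra\Lambda^2W$ vanishes on $\B$, and that $\theta(\lambda\mu)$ is decomposable for all $\lambda,\mu\in\Sigma$. Then $\theta(\lambda_1\lambda_2)\theta(\lambda_3\lambda_4)=0$.
\end{lem}

\begin{proof}
If two decomposable elements have a decomposable sum, their product is zero. Thus $\theta(\lambda\lambda_i)\theta(\lambda\lambda_j)=0$ for all $i,j$ and all $\lambda\in\Sigma$. This expression is a quadratic function of $\lambda$, so its vanishing on $\Sigma$ implies that it vanishes identically. The multilinear function $\theta(\lambda\mu)\theta(\lambda'\mu')$ is therefore alternating, and there is a linear map $\Theta\colon\Lambda^4V^{\#}\ra\Lambda^4W$ with $\Theta(ab)=\theta(a)\theta(b)$ for all $a,b\in\Lambda^2V^{\#}$.

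Suppose that $\Theta(\lambda_1\lambda_2\lambda_3\lambda_4)\neq0$. Passing to a quotient of $W$, we may assume that $\dim W=4$. Let $L$ be the span of $\lambda_1,\dots,\lambda_4$. Then $\Theta$ maps $\Lambda^4L$ isomorphically to $\Lambda^4W$. As the product $\Lambda^2L\otimes\Lambda^2L\ra\Lambda^4L$ is a perfect pairing, $\theta$ maps $\Lambda^2L$ injectively, and so isomorphically, to $\Lambda^2W$. Using these identifications, we regard $\theta$ and $\Theta$ as retractions onto $\Lambda^2L$ and $\Lambda^4L$, still satisfying $\Theta(ab)=\theta(a)\theta(b)$.

Define a linear retraction $\pi\colon V^{\#}\ra L$ by requiring that $\pi(\mu)\gamma=\Theta(\mu\gamma)$ for all $\gamma\in\Lambda^3L$. For $\lambda\in L$ and $b\in\Lambda^2L$ we have $\theta(\mu\lambda)b=\Theta(\mu\lambda b)=\pi(\mu)\lambda b$, and so $\theta(\mu\lambda)=\pi(\mu)\lambda$. Hence, for $\mu,\mu'\in V^{\#}$ and $\lambda,\lambda'\in L$,
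$$\theta(\mu\mu')\lambda\lambda'=\Theta(\mu\mu'\lambda\lambda')=-\theta(\mu\lambda)\theta(\mu'\lambda')=\pi(\mu)\pi(\mu')\lambda\lambda'.$$
It follows that $\theta=\Lambda^2\pi$. But $\pi$ is dual to the inclusion of a subgroup of $V$ of rank four, and $\theta(\B)=0$ says that $\B$ vanishes on this subgroup. This is a contradiction.
\end{proof}

\subsection{Projective representations of degree $p$}

Identify $\F_p$ with the group of $p$th roots of unity. If $E$ is elementary abelian, a homomorphism $\rho\colon E\ra PU(p)$ has a commutator form $\kappa(\rho)\in\Lambda^2E^{\#}$, given by the commutators of lifts to $U(p)$. This form is decomposable: otherwise it would be nondegenerate on a subgroup of rank four, whose twisted group algebra $M_{p^2}(\mathbb C)$ would then act on $\mathbb C^p$. Conversely, using two unitary matrices of order $p$ whose commutator is the scalar $e^{2\pi i/p}$, one sees that every decomposable form occurs.

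Let $\omega\in H^2(BPU(p))$ classify the central extension $SU(p)\ra PU(p)$. The classes in $H^2(BE)$ with zero commutator form are the Bocksteins. So if $\kappa(\rho)=\nu_1\wedge\nu_2$, then $\rho^*\omega$ is the sum of $\nu_1\nu_2$ and a Bockstein. If also $\kappa(\rho')=\nu_3\wedge\nu_4$, then, since the $Q_j$ are derivations which kill Bocksteins of degree one classes,
\begin{equation}\label{moore}
Q_0Q_1Q_2Q_3(\rho^*\omega\cdot\rho'^*\omega)=\pm\det\bigl((\beta\nu_i)^{p^j}\bigr)_{1\leq i\leq4,\ 0\leq j\leq3}.
\end{equation}
This is a Moore determinant. It is zero if the $\nu_i$ are linearly dependent. Otherwise it is a product of $p^3+p^2+p+1$ classes $\beta\nu$, with one nonzero $\nu$ from each line in their span.

\subsection{Proof of \thmref{lie thm}}

Let $I=\Sigma\times\Sigma$, so that $|I|=N$. For $i=(\lambda,\mu)\in I$, let $\kappa_i=\lambda\wedge\mu$. These forms span $\Lambda^2V^{\#}$. Let
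$$K=\Bigl\{\chi\in\F_p^I\ \Big|\ \sum_i\chi_i\kappa_i\in\B\Bigr\},$$
so that $\F_p^I/K\simeq\Lambda^2V^{\#}/\B$. Let $Z\subseteq\F_p^I\subset U(1)^I$ be the annihilator of $K$, and let
$$G=U(p)^I/Z.$$
This connected group is a central extension of $PU(p)^I$ by the torus $T=U(1)^I/Z$. Let $\omega_i\in H^2(BG)$ be pulled back from $\omega$ on the $i$th factor, and let
$$f=Q_0Q_1Q_2Q_3\bigl(\omega_{(\lambda_1,\lambda_2)}\,\omega_{(\lambda_3,\lambda_4)}\bigr).$$

We first show that $f$ restricts to zero on each elementary abelian $p$--subgroup $E<G$. Let $\theta_i\in\Lambda^2E^{\#}$ be the commutator form of the $i$th projection $E\ra PU(p)$. Commutators of lifts of elements of $E$ to $U(p)^I$ lie in $Z$, so $\sum_i\chi_i\theta_i=0$ for all $\chi\in K$. Thus there is a linear map $\theta\colon\Lambda^2V^{\#}\ra\Lambda^2E^{\#}$ which vanishes on $\B$ and sends each $\kappa_i$ to the decomposable form $\theta_i$. By \lemref{linear lemma}, $\theta_{(\lambda_1,\lambda_2)}\wedge\theta_{(\lambda_3,\lambda_4)}=0$. By \eqref{moore}, $f$ restricts to zero on $E$.

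We now map $\Gamma$ to $G$. Choose $\rho\colon V\ra PU(p)^I$ whose $i$th component has commutator form $\kappa_i$. Pulling back $G$ along $\rho$ gives a central extension of $V$ by $T$. A character of $T$ is an element $\chi\in\Z^I$ whose reduction mod $p$ lies in $K$. Pushing out along $\chi$ gives an extension of $V$ by $U(1)$ with commutator form $\sum_i\chi_i\kappa_i\in\B$. A central extension of $V$ by $U(1)$ is determined by its commutator form, so this one is a pushout of $\Gamma\ra V$, and it splits when pulled back to $\Gamma$. As $T$ is a product of circles, the composite $\Gamma\ra V\ra PU(p)^I$ lifts to a homomorphism $\Gamma\ra G$.

By \eqref{moore}, the pullback of $f$ to $\Gamma$ is a product of fewer than $p^4$ Bocksteins of nonzero elements of $V^{\#}$. \thmref{bockstein thm} now shows that $f^{p^{J-5}}\neq0$. \qed

\end{document}
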